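\documentclass[12pt]{article}

\usepackage{amsfonts,amsmath}
\usepackage{latexsym}

\title{Dimension-free stability of some versions of the Pr\'ekopa-Leindler inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\proof}{\noindent{\it Proof: }}
\newcommand{\proofbox}{\mbox{ $\Box$}\\}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Id}{{\rm Id}}

\newtheorem{lemma}{LEMMA}[section]
\newtheorem{theo}[lemma]{THEOREM}
\newtheorem{coro}[lemma]{COROLLARY}

\begin{document}

\maketitle

\begin{abstract}
Three inequalities for measures that are more log-concave than the
standard Gaussian are shown to be stable, with the optimal exponent, and
with constants depending neither on the dimension nor on the measure.
The first is the version of the Pr\'ekopa-Leindler inequality that
yields concentration of measure, the second is the logarithmic Sobolev
inequality of Bakry and \'Emery, and the third is the isoperimetric
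inequality of Bakry and Ledoux.
\end{abstract}

\section{The problem}

This paper is about the role of the dimension in the stability of the
following inequality of A. Pr\'ekopa \cite{Pre73} and
L. Leindler \cite{Lei72}.

\begin{theo}[Pr\'ekopa-Leindler]
\label{PL}
Let $\lambda\in(0,1)$, and let $F,G,M\geq 0$ be integrable on $\R^n$. If
$M((1-\lambda)x+\lambda y)\geq F(x)^{1-\lambda}G(y)^\lambda$ for all
$x,y\in\R^n$, then
$$
\int_{\R^n}M\geq\left(\int_{\R^n}F\right)^{1-\lambda}
\left(\int_{\R^n}G\right)^{\lambda}.
$$
\end{theo}

K.M. Ball, K.J. B\"or\"oczky \cite{BB10} and \cite{BB11} obtained
stability versions for log-concave $M$, on the line and for even
functions. After the papers K.J. B\"or\"oczky, A. De \cite{BoD} and
K.J. B\"or\"oczky, A. Figalli, J.P.G. Ramos \cite{BFR}, the optimal
exponent was reached by A. Figalli, P. van Hintum, M. Tiba \cite{FHT}:
if equality holds up to a factor $1+\varepsilon$, then the normalized $F$
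is within $O_{n,\lambda}(\sqrt\varepsilon)$ of a translate of the
normalized $G$ in $L_1$. For log-concave $G$,
J.M. Machado, J.P.G. Ramos \cite{MaR} gave the bound
$e^{O(n)}\sqrt{\varepsilon/(\lambda(1-\lambda))}$. Boxes with sides
$1\pm\frac1n$ show that some dependence on $n$ is necessary.

Yet the best known analytic consequences of Theorem~\ref{PL} are useful
precisely because they do not involve the dimension. We call a probability
measure $\mu$ on $\R^n$ {\it strongly log-concave} if it has a density
$e^{-V}$ where $V(x)-|x|^2/2$ is convex, the value $+\infty$ being
allowed. Examples are the standard Gaussian measure $\gamma$, and its
normalized restriction to any convex body. Taking $F=fe^{-V}$, $G=e^{-V}$
and $M=he^{-V}$ gives the version below, which goes back to
B. Maurey \cite{Mau91}, and to S.G. Bobkov, M. Ledoux \cite{BoL00}.

\begin{coro}
\label{PLmu}
Let $\mu$ be strongly log-concave and $\lambda\in(0,1)$. If the
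measurable functions $f,h\geq 0$ satisfy
\begin{equation}
\label{cond}
h((1-\lambda)x+\lambda y)\geq
f(x)^{1-\lambda}e^{-\lambda(1-\lambda)|x-y|^2/2}
\mbox{ \ for $x,y\in\R^n$},
\end{equation}
then $\int h\,d\mu\geq(\int f\,d\mu)^{1-\lambda}$.
\end{coro}

For indicator functions this yields Gaussian concentration. It turns into
the logarithmic Sobolev inequality as $\lambda\to0$, and into the dual form
of Talagrand's transportation inequality as $\lambda\to 1$.

We show that Corollary~\ref{PLmu} has a stability version with an absolute
constant. The point is to compare $f\mu$ with the exponential tilts of
$\mu$, rather than with its translates. For $b\in\R^n$, let
$$
d\mu_b=\ell_b\,d\mu,\qquad
\ell_b(x)=e^{\langle b,x\rangle-\Lambda(b)},\qquad
\Lambda(b)=\ln\int e^{\langle b,x\rangle}\,d\mu(x),
$$
and let $\mu+b$ be the translate of $\mu$ by $b$. Both measures are
strongly log-concave, and they coincide if $\mu=\gamma$. We write $W_2$ for
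the quadratic Wasserstein distance, and $d_H$ for the Hellinger distance;
that is, the $L_2$ distance of the square roots of the densities. The $L_1$
distance of the densities is at most $2d_H$.

\begin{theo}
\label{PLstab}
There is an absolute constant $c$ for which the following holds.
Let $\mu$ be a strongly log-concave measure on $\R^n$, let
$\lambda\in(0,1)$ and $\varepsilon>0$. If the measurable functions
$f,h\geq0$ satisfy (\ref{cond}), $\int f\,d\mu=1$ and
$\int h\,d\mu\leq e^\varepsilon$, then for some $b\in\R^n$,
$$
d_H(f\mu,\mu_b)^2+W_2(\mu_b,\mu+b)^2\leq
\frac{c\,\varepsilon}{\lambda(1-\lambda)}.
$$
\end{theo}
{\bf Remark } The order in both $\varepsilon$ and $\lambda$ is optimal.
Indeed, let $n=1$, $\mu=\gamma$, and let $f\mu$ be the centred Gaussian of
variance $1+t$ for small $t$. The smallest admissible $h$ has integral
$(1+(1-\lambda)t)^{1/2}(1+t)^{-(1-\lambda)/2}$. Thus $\varepsilon$ is of
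order $\lambda(1-\lambda)t^2$, while $\min_b d_H(f\mu,\mu_b)$ is of order
$|t|$.\\

In particular, the dimension disappears from the stability of
Theorem~\ref{PL} itself as soon as one of the two functions is Gaussian.

\begin{coro}
If in Theorem~\ref{PL}, $F$ is any probability density, $G$ is a Gaussian
density and $\int M\leq1+\varepsilon$ for $\varepsilon>0$, then for some
$b\in\R^n$,
$$
\int_{\R^n}\left(\sqrt{F(x)}-\sqrt{G(x-b)}\right)^2dx\leq
\frac{c\,\varepsilon}{\lambda(1-\lambda)}.
$$
\end{coro}

To see this, make $G$ standard by an affine map, and take $f=F/G$ and
$h=M/G$.

The heart of the paper is Section~\ref{secLS}, where we treat the limit case
$\lambda\to0$ (Theorem~\ref{LSstab}). Theorem~\ref{PLstab} is deduced in
Section~\ref{secPL}. Section~\ref{secIso} gives the corresponding result for
the isoperimetric inequality (Theorem~\ref{Isostab}), by a separate
argument. Until then, $\varphi\ll\psi$ means that $\varphi$ is at most an
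absolute constant times $\psi$.

\section{Two consequences of the theorems of Caffarelli and Talagrand}
\label{sectools}

For a probability measure $\nu=f\mu$, the relative entropy and the Fisher
information are
$$
H(\nu|\mu)=\int f\ln f\,d\mu,\qquad
I(\nu|\mu)=4\int|\nabla\sqrt f|^2\,d\mu,
$$
where in the second formula $\sqrt f$ is assumed to be locally Lipschitz.
One always has $d_H(\nu,\mu)^2\leq H(\nu|\mu)$. If $\mu$ is strongly
log-concave, then
\begin{equation}
\label{TLS}
\mbox{$\frac12$}\,W_2(\nu,\mu)^2\leq H(\nu|\mu)\leq
\mbox{$\frac12$}\,I(\nu|\mu).
\end{equation}
These are Talagrand's inequality and the logarithmic Sobolev inequality (see
\cite{BoL00}). The second one, applied to two tilts, shows that
\begin{equation}
\label{tilts}
d_H(\mu_a,\mu_b)\leq|a-b|.
\end{equation}

For standard facts on optimal transport, see C. Villani \cite{Vil09}. The
Brenier map between two smooth positive probability densities on $\R^n$ is a
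smooth diffeomorphism with symmetric positive definite derivative, by
Caffarelli's regularity theory (see D. Cordero-Erausquin,
A. Figalli \cite{CoF19}). The contraction theorem of
L.A. Caffarelli \cite{Caf00} says that the Brenier map from $\gamma$ to a
strongly log-concave measure is $1$-Lipschitz.

Let $\|\cdot\|$ be the Hilbert-Schmidt norm, and let
$\vartheta(t)=\min\{t,t^2\}$ for $t\geq 0$. We note that
$\vartheta(s+t)\leq4\vartheta(s)+4\vartheta(t)$, that
$\vartheta(st)\leq s\,\vartheta(t)$ for $s\leq1$, and that
$\vartheta(\sqrt t)$ is subadditive.

\begin{lemma}
\label{Poincare}
If $\alpha$ is strongly log-concave, and $G:\R^n\to\R^k$ is locally
Lipschitz with $|G|\leq1$, then
$$
\int\left|G-\int G\,d\alpha\right|^2d\alpha\ll
\int\vartheta(\|\nabla G\|)\,d\alpha.
$$
\end{lemma}
\proof By the contraction theorem, it is enough to consider $\alpha=\gamma$.
Let $X,X'$ be independent with law $\gamma$. The inequality of Maurey and
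Pisier \cite{Pis86} states that for convex $\Psi$,
$$
\E\,\Psi(G(X)-\E G(X))\leq
\E\,\Psi\left(\mbox{$\frac\pi2$}\,\nabla G(X)X'\right).
$$
We take $\Psi(y)=\sqrt{1+|y|^2}-1$, which lies between $\vartheta(|y|)/3$
and $\vartheta(|y|)$. On the left, $|y|^2\ll\Psi(y)$ because $|y|\leq2$. On
the right, $\Psi$ is a concave function of $|y|^2$, and we apply Jensen's
inequality in $X'$.
\proofbox

\begin{lemma}
\label{coupling}
Let $\alpha,\beta$ be strongly log-concave, and let $(X,Y)$ be an optimal
coupling of $\sigma=r\alpha$ and $\beta$, where $\sigma$ has finite second
moment. If $r(X)\leq4$ on an event $\Omega$ of probability $q>0$, then
$$
\left(\sqrt{\E(|X-Y|^2\,|\,\Omega)}-W_2(\alpha,\beta)\right)^2
\ll d_H(\sigma,\alpha)^2+\ln\frac1q.
$$
\end{lemma}
\proof Let $\sigma'$ and $\beta'$ be the laws of $X$ and $Y$ conditioned on
$\Omega$. A restriction of an optimal coupling is optimal, so the square
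root above is $W_2(\sigma',\beta')$. By the triangle inequality and
(\ref{TLS}), it suffices to bound $H(\sigma'|\alpha)$ and $H(\beta'|\beta)$.

Since $\beta'\leq\beta/q$, we have $H(\beta'|\beta)\leq\ln\frac1q$. Next,
$r'=d\sigma'/d\alpha\leq4/q$, and hence
$H(\sigma'|\alpha)\leq3\ln\frac1q$ if $q\leq\frac12$. If $q>\frac12$, then
$r'\leq 8$, and
$$
H(\sigma'|\alpha)\leq\int(r'-1)^2\,d\alpha\ll d_H(\sigma',\alpha)^2
\ll d_H(\sigma,\alpha)^2+H(\sigma'|\sigma),
$$
where $H(\sigma'|\sigma)\leq\ln\frac1q$.
\proofbox

\section{A stability version of the logarithmic Sobolev inequality}
\label{secLS}

For strongly log-concave $\mu$, the second inequality of (\ref{TLS}) is due
to D. Bakry, M. \'Emery \cite{BaE85}. Its deficit is
$$
\delta(\nu)=\mbox{$\frac12$}\,I(\nu|\mu)-H(\nu|\mu).
$$
For $\mu=\gamma$, J. Dolbeault, M.J. Esteban, A. Figalli, R.L. Frank,
M. Loss \cite{DEFFL} proved that $\min_b d_H(\nu,\gamma_b)^2\ll\delta(\nu)$.
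For general $\mu$, T.A. Courtade, M. Fathi \cite{CoF20} obtained
dimension-free estimates when $\ln(d\nu/d\mu)$ is Lipschitz, with constants
depending on the Lipschitz norm. A. Krist\'aly,
A. P\^{\i}rvuceanu \cite{KrP} derived an $L_1$ estimate with exponent
$\frac1{19}$ from the stability of the Pr\'ekopa-Leindler inequality. The
optimal exponent $\frac12$ was obtained along these lines in \cite{MaR} (see
also \cite{FHT}), with a constant depending on $n$. We extend the theorem of
\cite{DEFFL} to all strongly log-concave measures; the proof does not use
the Gaussian case.

\begin{theo}
\label{LSstab}
If $\mu$ is strongly log-concave on $\R^n$, and $\nu$ is a probability
measure with $I(\nu|\mu)<\infty$, then for some $b\in\R^n$,
$$
d_H(\nu,\mu_b)^2+W_2(\mu_b,\mu+b)^2\ll\delta(\nu).
$$
\end{theo}
{\bf Remark } In the first term the tilt cannot be replaced by a translate,
even for the $L_1$ distance. Let $n=2k+1$, and let $\mu$ be the normalized
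restriction of $\gamma$ to the convex body
$$
\{(s,x_1,\ldots,x_{2k}):\,|x_i|\leq r(1+(-1)^is/k)\mbox{ for all $i$}\},
$$
where $r>0$ is very small. Let $\nu$ be the tilt of $\mu$ by $e^s$. As
$r\to0$, the density of $s$ becomes proportional to
$e^{-s^2/2}(1-s^2/k^2)_+^k$, and so $\delta(\nu)\ll1/n$. If the first
coordinate of $b$ is at most $\frac12$ in absolute value, then the first
marginals of $\nu$ and $\mu+b$ stay apart. Otherwise the support of $\mu+b$
covers at most the fraction $(1-\frac1{4k})^k\leq e^{-1/4}$ of each section
of the body. Thus the $L_1$ distance of $\nu$ from all translates of $\mu$
is bounded away from zero.\\

The proof starts from the transport argument of
D. Cordero-Erausquin \cite{Cor02}. M. Fathi, E. Indrei,
M. Ledoux \cite{FIL16} obtained Gaussian stability estimates assuming a
Poincar\'e inequality for $\nu$. None is available here, since a mixture of
distant Gaussians may have small deficit (see R. Eldan, J. Lehec,
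Y. Shenfeld \cite{ELS20}). Instead, we apply Lemma~\ref{Poincare} for a tilt
of $\mu$, after cutting off the density and the transport map
simultaneously. The passage from a local estimate to a global one along a
flow follows the scheme of \cite{DEFFL}.

We call the pair $\mu=e^{-V}dx$, $\nu=f\mu$ {\it regular} if $V$ is smooth
with bounded Hessian, and $f$ is smooth with $\ln f$ and $\nabla f$ bounded.
For such a pair, let $T$ be the Brenier map from $\nu$ to $\mu$, and let
$$
\xi(x)=T(x)-x,\qquad E=\nabla\ln f+\xi.
$$

\begin{lemma}
\label{transport}
For a regular pair,
$\int\left(|E|^2+\vartheta(\|\nabla\xi\|)\right)d\nu\ll\delta(\nu)$.
\end{lemma}
\proof We have $\ln f=V-V\circ T+\ln\det\nabla T$, and
$V\circ T\geq V+\langle\nabla V,\xi\rangle+\frac12|\xi|^2$. If
$t_1,\ldots,t_n>0$ are the eigenvalues of $\nabla T$, then
$$
\ln f+\mbox{$\frac12$}|\xi|^2+\sum_i(t_i-1-\ln t_i)\leq
{\rm div}\,\xi-\langle\nabla V,\xi\rangle.
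$$
We multiply by a smooth cutoff function tending to $1$, and integrate by
parts with respect to $\nu$. As $\xi\in L_2(\nu)$, the integral of the right
hand side tends to $-\int\langle\nabla\ln f,\xi\rangle\,d\nu$. Therefore
$$
\int\Big(\mbox{$\frac12$}|E|^2+\sum_i(t_i-1-\ln t_i)\Big)d\nu\leq\delta(\nu).
$$
Finally,
$\vartheta(\|\nabla\xi\|)\leq\sum_i\vartheta(|t_i-1|)\ll\sum_i(t_i-1-\ln t_i)$.
\proofbox

We measure how far $\nu$ is from being extremal by
$$
\Theta(\nu)=\inf_{b\in\R^n}
\left(d_H(\nu,\mu_b)+\int\min\{1,|\xi+b|\}\,d\nu\right).
$$

\begin{lemma}
\label{local}
There are absolute constants $\eta,\delta_0>0$ such that if a regular pair
satisfies $\Theta(\nu)<\eta^2$ and $\delta(\nu)\leq\delta$ for some
$\delta\in(0,\delta_0)$, then for some $b\in\R^n$,
$$
d_H(\nu,\mu_b)^2+\int\min\{1,|\xi+b|^2\}\,d\nu+W_2(\mu_b,\mu+b)^2\ll\delta.
$$
\end{lemma}
\proof The value of $\eta\leq\frac1{100}$ will be fixed at (\ref{Gsmall});
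up to that point the implied constants do not depend on it. We choose $b_0$
with
$$
d_H(\nu,\mu_{b_0})+\int\min\{1,|\xi+b_0|\}\,d\nu<\eta^2.
$$
Let $\zeta(y)$ be $1$ if $|y|\leq2\eta$, be $0$ if $|y|\geq3\eta$, and be
linear in $|y|$ in between. Then $y\mapsto\zeta(y)y$ is $4$-Lipschitz, and is
bounded by $3\eta$. For $|b-b_0|\leq\eta$, we define
$$
\rho=\frac{d\nu}{d\mu_b},\qquad \chi=\frac{\rho}{1+\rho},\qquad
D=\xi+b,\qquad g=\chi\,\zeta(D),\qquad G=g\,D.
$$
Here $\chi\,\mu_b\leq\nu$, and $\nabla\ln\rho=E-D$ gives
\begin{equation}
\label{gradchi}
|\nabla\chi|\leq\chi\,(|E|+|D|).
\end{equation}
It follows from (\ref{tilts}) that $d_H(\nu,\mu_b)\leq2\eta$. Using
$|\chi-\frac12|\leq\frac12|\rho-1|$ for the lower bound, and Jensen's
inequality for the upper bound, we get
$\frac12-2\eta\leq\int\chi\,d\mu_b\leq\frac12$. In addition
$\nu(|D|>2\eta)\leq\nu(|\xi+b_0|>\eta)\leq\eta$, and hence
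\begin{equation}
\label{gmean}
0.47\leq\bar g\leq0.5\mbox{ \ for \ }\bar g=\int g\,d\mu_b.
\end{equation}

First we choose $b$. The vector $\int G\,d\mu_b$ depends continuously on
$b$, and
$$
\left|\int G\,d\mu_b-(b-b_0)\int\chi\,d\mu_b\right|\leq
4\int\min\{1,|\xi+b_0|\}\,d\nu\leq4\eta^2.
$$
Thus its scalar product with $b-b_0$ is positive when $|b-b_0|=\eta$. By
Brouwer's theorem, we may fix $b$ with $|b-b_0|\leq\eta$ and
$\int G\,d\mu_b=0$.

Next we show that $\rho$ is almost constant, and $D$ is small, on most of the
space with respect to $\mu_b$. Since $|D|\leq3\eta$ where $\zeta(D)\neq0$,
(\ref{gradchi}) yields
$$
\|\nabla G\|\leq\chi\,(|E|+4\|\nabla\xi\|)+3\eta\,|G|.
$$
Lemma~\ref{Poincare} for $\mu_b$, the bound $\chi\mu_b\leq\nu$ and
Lemma~\ref{transport} imply that
$\int|G|^2d\mu_b\ll\delta+\eta^2\int|G|^2d\mu_b$. We fix $\eta$ so small that
the last term can be absorbed, and obtain
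\begin{equation}
\label{Gsmall}
\int|G|^2\,d\mu_b\ll\delta.
\end{equation}
Similarly $|\nabla g|\leq\chi(|E|+\eta^{-1}\|\nabla\xi\|)+|G|$, and therefore
\begin{equation}
\label{gvar}
\int(g-\bar g)^2\,d\mu_b\ll\delta.
\end{equation}
Let $\Omega=\{\frac12\leq\rho\leq2,\ |D|\leq2\eta\}$, and consider a point
outside $\Omega$. If $|D|\leq2\eta$ there, then
$g=\chi\notin[\frac13,\frac23]$. If $|D|>2\eta$, then $g\leq\frac14$ or
$|G|\geq\eta/2$. So (\ref{gmean}), (\ref{Gsmall}) and (\ref{gvar}) show that
\begin{equation}
\label{Omegamu}
\mu_b(\Omega^c)\ll\delta.
\end{equation}
On $\Omega$ we have $g=\chi\geq\frac13$. Setting
$m=\bar g/(1-\bar g)\in[\frac12,1]$, we deduce that
\begin{equation}
\label{onOmega}
\int_\Omega(\sqrt\rho-\sqrt m)^2\,d\mu_b+\int_\Omega|D|^2\,d\nu\ll\delta.
\end{equation}

The main remaining task is to prove (\ref{Omegamu}) for $\nu$ in place of
$\mu_b$. The map $x\mapsto T(x)+b$ gives an optimal coupling of $\nu$ and
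$\mu+b$ with displacement $D$, to which we apply Lemma~\ref{coupling} with
$\alpha=\mu_b$. For small $\delta_0$ we have $\nu(\Omega)\geq\frac14$, and
so the event $\Omega$ yields $W_2(\mu_b,\mu+b)\ll1$. The set
$B=\{2<\rho<4\}$ has measure $q=\nu(B)\ll\delta$ by (\ref{Omegamu}). If
$q>0$, then Lemma~\ref{coupling} for the event $B$ yields
\begin{equation}
\label{band}
\int_B|D|^2\,d\nu\ll q\left(1+\ln\frac1q\right)\ll\delta\ln\frac1\delta,
\end{equation}
and the final bound is obvious if $q=0$.

We split $\nu$ into two parts along $B$. Let $\theta$ be $0$ where
$\rho\leq2$, be $\frac\pi2$ where $\rho\geq4$, and be linear in $\rho$ on
$B$. Then
$$
\nu(\rho\geq4)\leq p:=\int\sin^2\theta\,d\nu\leq\nu(\rho>2)
\leq2\,d_H(\nu,\mu_b)<\frac12.
$$
We add up the logarithmic Sobolev inequalities, with respect to $\mu$, for
the functions $f\cos^2\theta$ and $f\sin^2\theta$. With
$S(t)=-t\ln t-(1-t)\ln(1-t)$, the result is
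$$
H(\nu|\mu)-\int S(\sin^2\theta)\,d\nu+S(p)\leq
\mbox{$\frac12$}\,I(\nu|\mu)+2\int|\nabla\theta|^2\,d\nu.
$$
Both integrands vanish almost everywhere outside $B$, and
$|\nabla\theta|\ll|E|+|D|$ on $B$. Hence Lemma~\ref{transport} and
(\ref{band}) give
$$
p\ln\frac1p\leq S(p)\ll\delta\ln\frac1\delta.
$$
For small $\delta_0$ this forces $p\leq\sqrt\delta$. Thus
$\ln\frac1p\geq\frac12\ln\frac1\delta$, and the logarithms cancel:
$p\ll\delta$. We conclude that
$$
\nu(\Omega^c)\leq p+4\mu_b(\Omega^c)\ll\delta.
$$

Together with (\ref{Omegamu}) and (\ref{onOmega}), this gives
$\int\min\{1,|D|^2\}\,d\nu\ll\delta$ and
$\int(\sqrt\rho-\sqrt m)^2\,d\mu_b\ll\delta$. As $\sqrt\rho$ is a unit vector
in $L_2(\mu_b)$, we have $(1-\sqrt m)^2\ll\delta$, and hence
$d_H(\nu,\mu_b)^2\ll\delta$. Applying Lemma~\ref{coupling} to the event
$\Omega$ once more shows that $W_2(\mu_b,\mu+b)^2\ll\delta$.
\proofbox

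\noindent{\it Proof of Theorem~\ref{LSstab}: }
For $b=0$ the left hand side is at most $2$, so we may suppose that
$\delta(\nu)$ is less than a small absolute constant.

Let the pair be regular, and let $\delta>\delta(\nu)$ be small. We put
$\nu_t=(P_tf)\mu$, where $P_t$ is the semigroup generated by
$\Delta-\langle\nabla V,\nabla\rangle$. We recall from \cite{BGL14} that the
pairs $\mu,\nu_t$ are regular, that
$\frac{d}{dt}H(\nu_t|\mu)=-I(\nu_t|\mu)$, and that $e^{2t}I(\nu_t|\mu)$ is
non-increasing. In particular $\delta(\nu_t)\leq\delta(\nu)$.

With $\nu_\infty=\mu$, the path $\nu_t$ is continuous on $[0,\infty]$ in
total variation. By the uniqueness and the stability of optimal couplings,
the optimal coupling of $\nu_t$ and $\mu$ is weakly continuous in $t$. The
functions $\min\{1,|y-x+b|\}$ are uniformly bounded and uniformly Lipschitz,
and therefore $\Theta(\nu_t)$ is continuous on $[0,\infty]$, with
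$\Theta(\nu_\infty)=0$. According to Lemma~\ref{local},
$\Theta(\nu_t)<\eta^2$ implies $\Theta(\nu_t)\ll\sqrt\delta$. Thus
$\Theta(\nu_t)$ never takes the value $\eta^2/2$ if $\delta$ is small enough.
It follows that $\Theta(\nu)<\eta^2$, and Lemma~\ref{local} applies to $\nu$.

In the general case, we truncate $\sqrt f$, cut it off, mollify it, add a
small constant and normalize. This approximates $\sqrt f$ in $W^{1,2}(\mu)$,
and the entropy is lower semicontinuous. Then we replace $\mu$ by the law of
$\sqrt{1-t}\,X+\sqrt t\,X'$ for small $t$, where $X$ and $X'$ are independent
with laws $\mu$ and $\gamma$, and normalize again. This law is strongly
log-concave, and its potential is smooth with Hessian at most $t^{-1}\Id$. We
obtain regular pairs $\mu^{(k)},\nu^{(k)}$ tending to $\mu,\nu$ in total
variation, and vectors $b_k$ with
$$
\limsup_{k\to\infty}\left(d_H(\nu^{(k)},\mu^{(k)}_{b_k})^2+
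W_2(\mu^{(k)}_{b_k},\mu^{(k)}+b_k)^2\right)\ll\delta(\nu).
$$
As $\delta(\nu)$ is small, the measures $\mu^{(k)}+b_k$ give mass at least
$\frac12$ to a fixed ball for large $k$. Hence the $b_k$ are bounded, and we
may assume that $b_k\to b$. The $\mu^{(k)}$ have uniform Gaussian tails, so
$\mu^{(k)}_{b_k}\to\mu_b$ in total variation. The lower semicontinuity of
$W_2$ completes the proof.
\proofbox

\section{Pr\'ekopa-Leindler inequality for strongly log-concave measures}
\label{secPL}

S.G. Bobkov, I. Gentil, M. Ledoux \cite{BGL01} observed that
Corollary~\ref{PLmu} expresses the hypercontractivity of the Hamilton-Jacobi
equation, and is obtained by integrating the logarithmic Sobolev inequality;
formula (\ref{HJ}) below is theirs. For $\mu=\gamma$, stability estimates for
this hypercontractivity were derived from those for Theorem~\ref{PL} by
Z.M. Balogh, A. Krist\'aly \cite{BaK}. We argue in the opposite direction.
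Theorem~\ref{LSstab} describes the solution at some intermediate time, and
optimal transport carries this information back to $f$.\\

\noindent{\it Proof of Theorem~\ref{PLstab}: }
Let $f'$ be $\min\{f,R\}$ on $\{|x|\leq R\}$, and zero elsewhere. For large
$R$ we have $q=\int f'd\mu\geq e^{-\varepsilon}$. Then $f'/q$ and
$h/q^{1-\lambda}$ satisfy the conditions with $2\varepsilon$, and
$d_H(f'\mu/q,f\mu)^2\leq\varepsilon$. Therefore we may suppose that $f$ is
bounded, and vanishes for $|x|>R$. We may also suppose that
$$
\kappa=\frac{\varepsilon}{\lambda(1-\lambda)}
$$
is less than a small absolute constant, since otherwise $b=0$ works.

For $s\in(0,1)$, let
$$
w_s(z)=\sup_x\left(\ln f(x)-\frac{|z-x|^2}{2s}\right),\quad
f_s=e^{(1-s)w_s},\quad M_s=\int f_s\,d\mu,\quad
\nu_s=\frac{f_s\,\mu}{M_s}.
$$
Thus $f_s$ is the smallest function $h$ satisfying (\ref{cond}) with $s$ in
place of $\lambda$. We have $M_s\geq1$ by Corollary~\ref{PLmu}, and
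$M_\lambda\leq e^\varepsilon$. The function $w_s(z)$ is bounded above, and is
locally Lipschitz in $(s,z)$. Almost everywhere it satisfies
$|\nabla w_s|\leq(|z|+R)/s$ and $\partial_sw_s=\frac12|\nabla w_s|^2$.
Differentiating under the integral sign gives
\begin{equation}
\label{HJ}
\frac{d}{ds}\,\frac{\ln M_s}{1-s}=\frac{\delta(\nu_s)}{(1-s)^2}
\mbox{ \ for almost all $s$}.
\end{equation}
It follows that $\int_0^\lambda\delta(\nu_s)\,ds\leq\lambda\kappa$, and that
$\ln M_s\leq\kappa$ for $s\leq\lambda$. We fix $s\in(0,\lambda/2)$ with
$\delta(\nu_s)\leq2\kappa$. Theorem~\ref{LSstab} provides $a\in\R^n$ such that
\begin{equation}
\label{middle}
d_H(\nu_s,\mu_a)^2+W_2(\mu_a,\mu+a)^2\ll\kappa.
\end{equation}
We will show that $b=a/(1-s)$ has the required property.

Let $(X,Y)$ be the optimal coupling of $\nu=f\mu$ and $\mu$, let
$$
Z=(1-s)X+sY,\qquad D=Y-X+b,
$$
and let $\sigma$ be the law of $Z$. The definition of $f_s$ gives
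\begin{equation}
\label{pointwise}
f_s(Z)\geq f(X)^{1-s}e^{-s(1-s)|X-Y|^2/2}.
\end{equation}
By the displacement convexity of entropy due to R.J. McCann \cite{McC97}, and
then by (\ref{pointwise}),
$$
H(\sigma|\mu)\leq(1-s)H(\nu|\mu)-\frac{s(1-s)}2\,\E|X-Y|^2
\leq\int\ln f_s\,d\sigma.
$$
In other words $H(\sigma|\nu_s)\leq\ln M_s\leq\kappa$, and (\ref{middle})
yields
\begin{equation}
\label{sigma}
d_H(\sigma,\mu_a)^2\ll\kappa.
\end{equation}
The pair $(Z,Y+a)$ is an optimal coupling of $\sigma$ and $\mu+a$, and
$Y+a-Z=(1-s)D$. The event $\frac{d\sigma}{d\mu_a}(Z)\leq4$ has probability at
least $1-4d_H(\sigma,\mu_a)^2$. Using it in Lemma~\ref{coupling}, we deduce
from (\ref{middle}) and (\ref{sigma}) that
\begin{equation}
\label{Dsmall}
\E\min\{1,|D|^2\}\ll\kappa.
\end{equation}

Now we compare $f$ with the following multiple of $\ell_b$:
$$
k(x)=\exp\left(\langle b,x\rangle-\frac{s|b|^2}2-\frac{\Lambda(a)}{1-s}\right).
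$$
A direct calculation shows that for all $x,y$,
\begin{equation}
\label{kidentity}
\ell_a((1-s)x+sy)=k(x)^{1-s}\,e^{s(1-s)(|y-x+b|^2-|x-y|^2)/2}.
\end{equation}
Thus $k$ and $\ell_a$ satisfy (\ref{cond}) with parameter $s$.
Corollary~\ref{PLmu} gives $\int k\,d\mu\leq1$; that is, $k\leq\ell_b$. Let
$r=\sqrt{d\nu_s/d\mu_a}$ and $\omega=1/(1-s)\in[1,2]$, and hence
$f_s=M_sr^2\ell_a$. Combining (\ref{pointwise}) and (\ref{kidentity}) leads to
$$
f(X)\leq M_s^{\omega}\,r(Z)^{2\omega}\,\ell_b(X)\,e^{s|D|^2/2}.
$$
For $\psi=\min\{2,r^{-\omega}\}$, we deduce that
\begin{equation}
\label{affinity}
\int\sqrt{f\ell_b}\,d\mu\geq e^{-\kappa}\,\E\left(\psi(Z)e^{-|D|^2}\right)
\geq e^{-\kappa}\left(\int\psi\,d\sigma-2\,\E\min\{1,|D|^2\}\right).
\end{equation}

It remains to estimate $\int\psi\,d\sigma$. We have
$$
|\psi-1|\ll|r-1|\mbox{ \ and \ }1-\omega(r-1)-\psi\ll(r-1)^2.
$$
Here $\int(r-1)\,d\mu_a\leq0$, and $\int(r-1)^2d\mu_a\ll\kappa$ by
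(\ref{middle}). Therefore $1-\int\psi\,d\mu_a\ll\kappa$. For
$u=\sqrt{d\sigma/d\mu_a}$, the Cauchy-Schwarz inequality, the bound
$|\psi-1|\leq1$ and (\ref{sigma}) give
$$
\left|\int\psi\,d\sigma-\int\psi\,d\mu_a\right|=
\left|\int(\psi-1)\left(2(u-1)+(u-1)^2\right)d\mu_a\right|\ll\kappa.
$$
Substituting these estimates and (\ref{Dsmall}) into (\ref{affinity}), we
conclude that
$$
d_H(\nu,\mu_b)^2=2-2\int\sqrt{f\ell_b}\,d\mu\ll\kappa.
$$

Finally, we apply Lemma~\ref{coupling} to the coupling $(X,Y+b)$, with
$\alpha=\mu_b$ and $\beta=\mu+b$, on the event where
$\frac{d\nu}{d\mu_b}(X)\leq4$ and $|D|\leq1$. The complement of this event has
probability $\ll\kappa$, and so (\ref{Dsmall}) yields
$W_2(\mu_b,\mu+b)^2\ll\kappa$.
\proofbox

\section{A stability version of the Bakry-Ledoux isoperimetric inequality}
\label{secIso}

The perimeter $P_\mu(A)$ of a Borel set $A$ is the infimum of
$\liminf\int|\nabla\varphi_k|\,d\mu$ over Lipschitz functions
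$\varphi_k:\R^n\to[0,1]$ tending to ${\bf 1}_A$ in $L_1(\mu)$. If $\mu$ has a
smooth positive density and $A$ has smooth boundary, then it is the total mass
of the weighted surface measure $dP_\mu=e^{-V}d{\cal H}^{n-1}$ on
$\partial A$. Let $J=\Phi'\circ\Phi^{-1}$, where $\Phi$ is the standard normal
distribution function. The function $J$ is strictly concave on $[0,1]$, and
$J(t)=J(1-t)$. D. Bakry, M. Ledoux \cite{BaL96} proved for strongly
log-concave $\mu$ that
\begin{equation}
\label{BL}
P_\mu(A)\geq J(\mu(A))\geq\mbox{$\frac12$}\min\{\mu(A),\mu(A^c)\}.
\end{equation}

For $\mu=\gamma$, stability with the optimal exponent $\frac12$ is due to
A. Cianchi, N. Fusco, F. Maggi, A. Pratelli \cite{CFMP11}. After work by
E. Mossel, J. Neeman \cite{MoN15} and R. Eldan \cite{Eld15}, it was made
dimension-free in \cite{BBJ17}, in the following strong form.

\begin{theo}[Barchiesi, Brancolini, Julin]
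\label{BBJ}
There is an absolute constant $c$ such that if $\gamma(K)=v\in(0,1)$ for a
Borel set $K\subset\R^n$, then
$$
J(v)-\left|\int_Kx\,d\gamma\right|\leq
c\,(1+\Phi^{-1}(v)^2)\,(P_\gamma(K)-J(v)).
$$
\end{theo}

Beyond the Gaussian case, C.H. Mai, S. Ohta \cite{MaO21} obtained every
exponent less than $\frac19$. Their result holds on weighted Riemannian
manifolds, and compares $A$ with a sublevel or superlevel set of a certain
$1$-Lipschitz function. We only consider $\R^n$, where we reach the optimal
exponent, and compare $A$ with a half-space.

\begin{theo}
\label{Isostab}
Let $\mu$ be strongly log-concave on $\R^n$, and let $\tau\in(0,\frac12]$. If
$\mu(A)=v\in[\tau,1-\tau]$ and $P_\mu(A)\leq J(v)+\delta$ for $\delta>0$, then
some half-space $L$ satisfies
$$
\mu(A\Delta L)\leq c(\tau)\sqrt\delta,
$$
where $c(\tau)$ depends only on $\tau$.
\end{theo}
\proof In this proof the implied constants may depend on $\tau$, and we
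suppose that $\delta$ is small in terms of $\tau$. We may also suppose that
$V$ is smooth and finite, and that $\partial A$ is smooth. Indeed, take a
smooth function $\varphi_k$ in the definition of $P_\mu(A)$, regularize $\mu$
as in Section~\ref{secLS}, and select a regular superlevel set of $\varphi_k$
by the coarea formula. This changes $\mu$ and $A$ arbitrarily little, and
costs at most a factor $2$ in $\delta$ and $\tau$. We write $P=P_\mu(A)$.

First we find the normal of $L$. Let $T$ be the Brenier map from $\gamma$ to
$\mu$, let $K=T^{-1}(A)$, and let $N_A$ and $N_K$ be the exterior unit
normals. The contraction theorem says that $Q=(\nabla T)^{-1}\geq\Id$. By
change of variables, $T$ maps the vector measure $QN_K\,dP_\gamma$ on
$\partial K$ to the vector measure $N_A\,dP_\mu$ on $\partial A$. In
particular
$$
J(v)\leq P_\gamma(K)\leq\int_{\partial K}|QN_K|\,dP_\gamma=P\leq J(v)+\delta.
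$$
As $|QN_K-N_K|^2\leq(|QN_K|-1)(|QN_K|+1)$, the Cauchy-Schwarz inequality gives
$\int|QN_K-N_K|\,dP_\gamma\ll\sqrt\delta$. We choose coordinates so that
$\int N_K\,dP_\gamma=-\int_Kx\,d\gamma$ is a non-negative multiple of $e_1$.
Then Theorem~\ref{BBJ} yields $\int|N_K-e_1|^2dP_\gamma\ll\delta$. Hence the
component $N'$ of $N_A$ orthogonal to $e_1$ satisfies
\begin{equation}
\label{flat}
\int_{\partial A}|N'|\,dP_\mu\ll\sqrt\delta.
\end{equation}

Let $\alpha(s)$ and $\beta(s)$ be the integrals of $e^{-V}$ over the sections
of $A$ and of $A^c$ by the hyperplane $\{x_1=s\}$. The conditional measures of
$\mu$ on these hyperplanes are strongly log-concave. Thus (\ref{BL}), the
coarea formula and (\ref{flat}) imply
\begin{equation}
\label{sections}
\int_\R\min\{\alpha,\beta\}\,ds\leq2\int_{\partial A}|N'|\,dP_\mu\ll\sqrt\delta.
\end{equation}
(If $n=1$, then the left hand side is zero.)

Next we claim that
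\begin{equation}
\label{density}
\alpha+\beta\ll1.
\end{equation}
Let the log-concave density $\alpha+\beta$ attain its maximum $m$ at $s^*$. It
is well known that $\int|x_1-s^*|\,d\mu\leq c_0/m$ for an absolute constant
$c_0$. So for $k=\tau m/(2c_0)$, the slab $\{k|x_1-s^*|\leq1\}$ has measure at
least $1-\tau/2$. The measure $e^{-k^2(x_1-s^*)^2/2}\mu$ becomes proportional
to a strongly log-concave one if the first coordinate is multiplied by $k$.
Applying (\ref{BL}) to it, we obtain
$$
\frac{\tau}{4\sqrt e}\leq\int_{\partial A}\left(\frac1k+|N'|\right)dP_\mu.
$$
By (\ref{flat}) we have $k\ll1$, which proves (\ref{density}).

According to (\ref{sections}), $A$ is close to a union of hyperplanes. We have
to show that these essentially form a half-space. Let
$$
F(s)=\int_{-\infty}^s\alpha,\qquad G(s)=\int_{-\infty}^s\beta,\qquad
p(s)=\int_{\partial A\cap\{x_1<s\}}dP_\mu.
$$
We apply (\ref{BL}) to the four pieces into which $\{x_1=s\}$ cuts $A$ and
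$A^c$. For almost all $s$, this gives
\begin{eqnarray}
\label{fourA}
p+\alpha\geq J(F),&\quad&P-p+\alpha\geq J(v-F),\\
\label{fourB}
p+\beta\geq J(G),&\quad&P-p+\beta\geq J(1-v-G).
\end{eqnarray}
The function $J(t)+J(v-t)-J(v)$ is concave on $[0,v]$, vanishes at the
endpoints, and is bounded below at $v/2$ by a positive constant depending on
$\tau$. The same holds with $1-v$ in place of $v$. Adding the two inequalities
in each row, we get
\begin{equation}
\label{rows}
\min\{F,v-F\}\ll\alpha+\delta,\qquad\min\{G,1-v-G\}\ll\beta+\delta.
\end{equation}

We fix $\kappa\in(0,\tau/4)$ depending only on $\tau$ such that
$J(t)\geq\frac78J(v)$ whenever $|t-v|\leq\kappa$, and consider the intervals
$$
I_F=\{\kappa\leq F\leq v-\kappa\},\qquad I_G=\{\kappa\leq G\leq1-v-\kappa\}.
$$
By (\ref{density}) their lengths are bounded below. On $I_F$, the function
$\alpha$ is bounded below by (\ref{rows}), and hence
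$\beta\ll\min\{\alpha,\beta\}$. Thus (\ref{sections}) gives
$\int_{I_F}\beta\ll\sqrt\delta$. In particular $G$ varies by $\ll\sqrt\delta$
on $I_F$, and $\beta\ll\sqrt\delta$ on a subset of $I_F$ of positive measure.
Using (\ref{rows}) again, and arguing in the same way on $I_G$, we conclude
that
$$
\min\{G,1-v-G\}\ll\sqrt\delta\mbox{ on $I_F$},\qquad
\min\{F,v-F\}\ll\sqrt\delta\mbox{ on $I_G$}.
$$
It follows that the two intervals are disjoint. Reversing the first axis if
necessary, we have $s_1=\max I_F<s_2=\min I_G$, and then
\begin{equation}
\label{ends}
G(s_1)+v-F(s_2)\ll\sqrt\delta.
\end{equation}

On $[s_1,s_2]$ we have $F\geq v-\kappa$ and $G\leq\kappa$. So (\ref{fourA}) and
(\ref{fourB}) show that both $p+\alpha$ and $P-p+\beta$ are at least
$\frac78J(v)$ there, while $P\leq\frac54J(v)$. Since $p$ is non-decreasing,
there is $s_0\in[s_1,s_2]$ such that $p\leq P/2$ on $(s_1,s_0)$, and
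$p\geq P/2$ on $(s_0,s_2)$. Then $\alpha\geq J(v)/4$ almost everywhere on the
first interval, and $\beta\geq J(v)/4$ almost everywhere on the second. By
(\ref{density}) and (\ref{sections}),
$$
\int_{s_1}^{s_0}\beta+\int_{s_0}^{s_2}\alpha\ll
\int_\R\min\{\alpha,\beta\}\ll\sqrt\delta.
$$
Together with (\ref{ends}), this shows that $L=\{x_1<s_0\}$ satisfies
$\mu(A\Delta L)=G(s_0)+v-F(s_0)\ll\sqrt\delta$.
\proofbox

\end{document}
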